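# Strichartz estimates without loss for two-dimensional gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a priori estimates for two-dimensional gravity water waves with initial velocity in $H^s$, $s>9/8$, one eighth of a derivative above scaling. The data may be large and the bottom is arbitrary. Up to an arbitrarily small loss, the solutions gain as much regularity in $L^4_tL^\infty_x$ as those of the linearized equation.

## 1. Introduction

This paper concerns the lowest regularity at which a gravity water wave can be controlled, for a short time, by the size of its data. Alazard, Burq and Zuily [7] showed that dispersion allows one to go below the Lipschitz threshold for the velocity. For two-dimensional waves with velocity in $H^s(\mathbf R)$, their condition is $s>\frac32-\frac1{24}$. We prove their estimate, under the same assumptions, for $s>\frac32-\frac38$. The lowest index reached so far was $\frac32-\frac14$, in infinite depth and under a smallness condition [3].

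The proof has two parts. We first parametrize the free surface so that the transport velocity becomes cubic in the unknowns, and we remove the remaining quadratic terms by a normal form. We then prove a Strichartz estimate for the reduced equation, using the fact that its coefficients are more regular along the rays than they are uniformly.

### 1.1 Equations and assumptions on the fluid domain

Let $\mathcal O\subset\mathbf R^2$ be open and connected. The fluid occupies $\Omega(t)=\{(x,y)\in\mathcal O:\ y<\eta(t,x)\}$, and gravity is normalized to $1$. For $f\in H^{1/2}(\mathbf R)$, let $u$ be the variational harmonic function in $\Omega(t)$ equal to $f$ on the free surface, with the Neumann condition on the rest of the boundary. Set
$$(V_f,B_f)=\nabla u|_{y=\eta},\qquad G(\eta)f=B_f-\eta_xV_f .$$
The water waves equations are
$$
\eta_t=G(\eta)\psi,\qquad \psi_t+\eta+\frac12\psi_x^2-\frac12\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{1+\eta_x^2}=0. \tag{1.1}
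$$
We write $(V,B)=(V_\psi,B_\psi)$. The Taylor coefficient $a$, which is minus the vertical derivative of the pressure at the surface, satisfies (see [5, 6])
$$
(\partial_t+V\partial_x)V=-a\eta_x,\qquad(\partial_t+V\partial_x)B=a-1. \tag{1.2}
$$

**Assumption 1.1.** Fix $T_0\in(0,1]$ and $h_0,a_0>0$. We consider solutions of (1.1) such that:

1. $(\eta,\psi)\in C^1([0,T_0];H^{s_0}\times H^{s_0})$ with $s_0$ large enough;
2. $\{\eta(t,x)-h_0<y<\eta(t,x)\}\subset\mathcal O$ for all $t\in[0,T_0]$;
3. $a\ge a_0$ on $[0,T_0]\times\mathbf R$.

We use three facts about $G(\eta)$ from [4, 6]. It is symmetric. One has $\|\nabla u\|_{L^2(\Omega)}\le C\|f\|_{H^{1/2}}$, where $C$ depends on $h_0$ and $\|\eta\|_{W^{1,\infty}}$. Finally, for smooth $\eta$ and $f$, Lannes' formula [12] holds:
$$
\partial_t(G(\eta)f)=G(\eta)(f_t-B_f\eta_t)-\partial_x(V_f\eta_t). \tag{1.3}
$$

### 1.2 Regularity thresholds

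Regularity is measured by $\eta\in H^{s+1/2}$ and $(V,B)\in H^s$. The scaling index is $s=1$. Local well-posedness is known in the following ranges.

| Reference | Range | Setting |
|---|---|---|
| Alazard–Burq–Zuily [6] | $s>3/2$ | large data, general bottom |
| Alazard–Burq–Zuily [7] | $s>35/24$ | same |
| Ai [1] | $s>7/5$ | same |
| Ai [2] | $s>11/8$ | same |
| Ai–Ifrim–Tataru [3] | $s\ge5/4$ | infinite depth, small scale-invariant norm |

The result of [2] rests on a Strichartz estimate without loss which is $L^2$ in time. That of [3] uses no dispersion and rests on balanced cubic energy estimates.

For surfaces of dimension $d\ge2$, in infinite depth and for small critical norm, Ifrim, Pineau and Tataru [10] recently came within $1/12$ of scaling when $d=2$, and went down to scaling when $d\ge3$. Their theorem excludes $d=1$. Both [3] and [10] announce further work on that case, which to our knowledge has not appeared.

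### 1.3 A priori estimates

As in [7], set
$$
\begin{aligned}
M_s(T)&=\|(\psi,\eta,B,V)\|_{C^0([0,T];H^{s+1/2}\times H^{s+1/2}\times H^s\times H^s)},\\
Z_r(T)&=\|\eta\|_{L^4([0,T];W^{r+1/2,\infty})}+\|(B,V)\|_{L^4([0,T];W^{r,\infty})},
\end{aligned}
$$
and $M_{s,0}=M_s(0)$. Our main result is the following.

**Theorem 1.2.** *Let*
$$\frac98<s<\frac32,\qquad \frac34<r<s-\frac38,\qquad r\ne1 .$$
*For every $K_0>0$ there are $K_1>0$ and $T_1\in(0,T_0]$ such that every solution satisfying Assumption 1.1 and $M_{s,0}\le K_0$ satisfies $M_s(T_1)+Z_r(T_1)\le K_1$.*

**Remark 1.3.** (i) Larger values of $s$ are covered by [7].

(ii) The gain of $1/8$ over the Sobolev embedding cannot be improved, even for the linearized equation. Indeed, if $\hat u_0$ is a bump of width $\lambda^{3/4}$ at frequency $\lambda$, then $\|e^{-it|D|^{1/2}}u_0\|_{L^\infty}\gtrsim\lambda^{3/8}\|u_0\|_{L^2}$ for $|t|\le1$.

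(iii) For such a packet, normalized in $H^s$, the nonlinear Stokes correction to the time frequency has size $\lambda^{9/4-2s}$. Heuristically, $9/8$ is therefore the index below which the waves stop dispersing linearly. We do not prove this, and the range $1<s\le9/8$ remains open.

(iv) Like the main theorem of [7], Theorem 1.2 is an a priori estimate. We do not address existence and uniqueness for rough data.

### 1.4 Strichartz estimates

Throughout, $\mathcal F$ denotes a non-decreasing function which may change from line to line. The main step is the following estimate.

**Theorem 1.4.** *Let $s,r$ be as above and $r<r'<s-\frac38$, $r'\ne1$. Under Assumption 1.1, for all $T\le T_0$,*
$$Z_{r'}(T)\le\mathcal F\big(M_s(T)+Z_r(T)\big).$$

Several ideas in the proof come from earlier work.

- In infinite depth, the identities of Section 3 are forms of those of Wu [16, 18] and of Hunter, Ifrim and Tataru [9].
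- Wu [17] introduced a change of coordinates which makes the transport velocity quadratic.
- The normal form of Section 5 is a paradifferential version of an unknown used in [18], and its estimates are balanced in the sense of [3].
- The use of local smoothing to improve the coefficients along the rays is due to Ai [2].
- The wave packet method goes back to Smith [14], Tataru [15] and Koch–Tataru [11].

What we add is the coordinate of Section 4, in which the transport velocity is cubic, and the observation that its derivative is then Hölder of order $1/3$ along the rays. This is exactly what the wave packet method requires.

## 2. Notations and multilinear estimates

### 2.1 Notations

Let $I=[0,T]$ and
$$\sigma=s-1,\qquad s_1=s-\tfrac12,\qquad\vartheta=\tfrac14+4\varepsilon,$$
where $0<\varepsilon<1/100$ is such that $\frac12+\vartheta\le r$. Then $\sigma>\frac18+4\varepsilon$. We denote the Zygmund spaces by $C^\tau$, and the Hölder seminorm on an interval $J$ by $[f]_{\theta,J}$. Set
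$$N(t)=1+\|\eta(t)\|_{C^{1+\vartheta}}+\|(V,B)(t)\|_{C^{1/2+\vartheta}},$$
so that $\|N\|_{L^4(I)}\le C(1+Z_r(T))$. The symbol $\lesssim$ hides a constant $\mathcal F(M_s(T))$, while $\mathcal F$ alone stands for $\mathcal F(M_s(T)+Z_r(T))$.

The algebra $H^{s_1}$ embeds in $C^\sigma$ and multiplies $H^\tau$ for $0\le\tau\le s_1$. We call a change of variable *admissible* if it is bi-Lipschitz and its derivative lies in $1+H^{s_1}$, with bounds $\lesssim1$. By the chain rule, such a map and its inverse preserve $H^\tau$ for $0\le\tau\le1+s_1$, and $C^\tau$ for $0<\tau<1+\sigma$, $\tau\neq1$.

Let $P$ and $\bar P$ be the projections on negative and positive frequencies. A function is *holomorphic* if its spectrum lies in $(-\infty,0]$. For dyadic $\lambda$, let $S_\lambda$ be a smooth even cutoff equal to $1$ for $|\xi|\le\lambda$ and supported in $|\xi|\le2\lambda$. Put
$$\Delta_\lambda=S_\lambda-S_{\lambda/2},\quad\Pi_\lambda=P\Delta_\lambda,\quad\bar\Pi_\lambda=\bar P\Delta_\lambda,\quad f_\lambda=\Pi_\lambda f,\quad f^\lambda=S_{2\lambda}f .$$
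If $\bar g$ is holomorphic, inspection of the spectra gives
$$
\Pi_\lambda(fg)=\Pi_\lambda\sum_{\nu\ge\lambda/4}f_\nu\, g^\nu . \tag{2.1}
$$

### 2.2 A trilinear form

With $\delta_hf=f-f(\cdot-h)$, define
$$\mathcal T(f_1,f_2;k)=\frac1{2\pi}\int\frac{\delta_hf_1\,\delta_hf_2}{h^2}\,k(\cdot-h)\,dh,\qquad Q(f_1,f_2)=\mathcal T(f_1,f_2;1).$$
Since $|D|f=\frac1\pi\,\mathrm{p.v.}\!\int h^{-2}\delta_hf\,dh$, the symbol of $\mathcal T$ is
$$\tfrac12\big(|\xi_1+\xi_3|+|\xi_2+\xi_3|-|\xi_3|-|\xi_1+\xi_2+\xi_3|\big).$$
It vanishes when $|\xi_3|\ge|\xi_1|+|\xi_2|$. The symbol of $Q$ is $\min(|\xi_1|,|\xi_2|)\mathbf 1_{\xi_1\xi_2<0}$. In particular,
$$
Q(f,g)=-iP(f\,\partial g)+i\bar P(\partial f\, g)\quad\text{if $f$ and $\bar g$ are holomorphic.} \tag{2.2}
$$
We also have
$$
Q(f,uv)=u\,Q(f,v)+\mathcal T(f,u;v). \tag{2.3}
$$

**Lemma 2.1.** *Let $\tau>0$, $\mu\ge0$ and $0<\theta_1,\theta_2<1$. Let $\mathcal B^\tau$ be either $H^\tau$ or $C^\tau$, and suppose that $\|S_\kappa k\|_{L^\infty}\le m_3\kappa^\mu$ for $\kappa\ge1$. Then*
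$$\|\mathcal T(f_1,f_2;k)\|_{\mathcal B^\tau}\le Cm_3\big(\|f_1\|_{\mathcal B^{\tau+\mu+1-\theta_2}}\|f_2\|_{C^{\theta_2}}+\|f_2\|_{\mathcal B^{\tau+\mu+1-\theta_1}}\|f_1\|_{C^{\theta_1}}\big).$$

*Proof.* Write $\mathcal T$ as a sum of terms $\mathcal T(\Delta_\kappa f_1,S_\kappa f_2;k)$ and $\mathcal T(S_{\kappa/2}f_1,\Delta_\kappa f_2;k)$, with the usual modification for $\kappa=1$. In each of them $k$ may be replaced by $S_{4\kappa}k$, so the spectrum lies in $|\xi|\le C\kappa$. The $L^p$ norm of the first term is at most
$$Cm_3\kappa^\mu\|\Delta_\kappa f_1\|_{L^p}\|f_2\|_{C^{\theta_2}}\int\min(1,\kappa|h|)\,|h|^{\theta_2-2}dh,$$
and the integral equals $C\kappa^{1-\theta_2}$. The second term is symmetric. As $\tau>0$, we can sum over $\kappa$. ∎

The next lemma is a local version. Let $J_\rho$ be the interval of radius $\rho$ about a fixed point.

**Lemma 2.2.** *Let $\ell>0$. For $j=1,2$, assume that $[f_j]_{\theta_j,J_\rho}\le m_j\rho^{\gamma_j}$ for all $\rho\ge\ell$, where $\theta_j\ge\frac12$, $\gamma_j\ge0$ and $\theta_j+\gamma_j<1$. Assume that one of the following holds:*

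- *$\|k\|_{L^\infty}\le m_3$, in which case we set $\mu=0$;*
- *$k=\partial f_3$ with $[f_3]_{3/4,\mathbf R}\le m_3$, in which case we set $\mu=\frac14$.*

*If $\theta_1+\theta_2>1+\mu$, then for $\rho\ge\ell$,*
$$\operatorname*{osc}_{J_\rho}\mathcal T(f_1,f_2;k)\le Cm_1m_2m_3\,\rho^{\omega},\qquad\omega=\theta_1+\gamma_1+\theta_2+\gamma_2-1-\mu .$$

*Proof.* Normalize $m_j=1$. On an interval of length comparable to $l$, use the submultiplicative norm $\|\varphi\|_l=\|\varphi\|_{L^\infty}+l^{1/2}[\varphi]_{1/2}$. If $\varphi$ is supported there, then $|\int\varphi k|\le Cl^{1-\mu}\|\varphi\|_l$. In the second case this is Young's inequality [19], which applies because $\frac12+\frac34>1$.

Let $\alpha\in J_\rho$ and integrate in $\alpha'=\alpha-h$. Split the integral with a smooth cutoff in $\alpha'$, equal to $1$ on $J_{2\rho}$ and supported in $J_{4\rho}$.

In the near part, decompose smoothly into $|h|\sim l\le C\rho$. There $\|\delta_hf_j\|_l\le C\rho^{\gamma_j}l^{\theta_j}$. The near part is thus bounded by
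$$C\rho^{\gamma_1+\gamma_2}\sum_l l^{\theta_1+\theta_2-1-\mu}\le C\rho^\omega .$$

In the far part, decompose according to the distance $l\ge2\rho$ from $\alpha'$ to the centre. There $\|\delta_hf_j\|_l\le Cl^{\theta_j+\gamma_j}$. When $\alpha$ moves in $J_\rho$, the function $\delta_hf_j$ of $\alpha'$ changes by a constant of size $O(\rho^{\theta_j+\gamma_j})$, and $h^{-2}$ changes by $O(\rho l^{-3})$ in norm. The oscillation is therefore at most
$$C\sum_l l^\omega\big((\rho/l)^{\theta_1+\gamma_1}+(\rho/l)^{\theta_2+\gamma_2}\big).$$
This is $O(\rho^\omega)$ because $\omega<\theta_j+\gamma_j$. ∎

## 3. Conformal variables

### 3.1 The conformal map

We map the lower half-plane onto the whole region $\{y<\eta\}$, regardless of the bottom. Let $z(t,\alpha)$ be the boundary value of the map, and set $X=\operatorname{Re}z$ and $Y=1/z_\alpha$.

**Lemma 3.1.** *The map can be normalized so that $z-\alpha$ is holomorphic and belongs to $L^2$. Then $X$ is admissible, and*
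$$\|z_\alpha-1\|_{H^{s_1}}+\|Y-1\|_{H^{s_1}}\lesssim1,\qquad\|Y\|_{C^\vartheta}\lesssim N .$$

*Proof.* Let $\tilde\eta$ be the bounded harmonic extension of $\eta$ to $\{y<\eta\}$. The imaginary part of the inverse map is $y-\tilde\eta$. The surface is $C^{1+\sigma}$, so Schauder's estimate and Hopf's lemma (see [13]) bound $\partial_y(y-\tilde\eta)$ from below and $|\nabla(y-\tilde\eta)|$ from above on the surface. By the maximum principle the same bounds hold below it.

Hence the conformal map has derivative of modulus $\sim1$, and $X$ is bi-Lipschitz. After a horizontal translation,
$$z-\alpha=2iP(\eta\circ X),\qquad\log z_\alpha=2iP(\arctan\eta_x\circ X).$$
Since $s_1<1$, the estimates follow from the second formula. ∎

By the implicit function theorem applied to the first formula, $z-\alpha$ is smooth in time with values in high Sobolev spaces. In particular $z_tY$ is holomorphic and belongs to $L^2$.

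Set $R=(V-iB)\circ X$. The kinematic condition says that $z_t+bz_\alpha=\bar R$ for a real function $b$. Then $D_t=\partial_t+b\partial_\alpha$ is the derivative along the fluid particles, and (1.2) reads
$$
D_tR=E+i,\qquad E=-\big(a(\eta_x+i)\big)\circ X=-iAY,\qquad A=\frac{|z_\alpha|^2}{X_\alpha}\,a\circ X . \tag{3.1}
$$
Thus $A\gtrsim1$ and $|E|\ge a_0$. Projecting the identity $b=\bar RY-z_tY$ gives $b=2\operatorname{Re}P(R\bar Y)$. By (2.1),
$$
\|(R,b)\|_{H^s}\lesssim1,\qquad\|(R,b)\|_{C^{1/2+\vartheta}}\lesssim N,\qquad\|z_t\|_{L^2\cap L^\infty}\lesssim1 . \tag{3.2}
$$

### 3.2 The contribution of the bottom

For real $f=f(\alpha)$, define
$$\mathcal Gf=X_\alpha\,\big(G(\eta)(f\circ X^{-1})\big)\circ X,\qquad\mathcal Hf=f_\alpha-i\mathcal Gf .$$
If $u$ is the variational extension of $f\circ X^{-1}$, then $\mathcal Hf=z_\alpha(u_x-iu_y)\circ z$. Formula (1.3) becomes
$$
\partial_t(\mathcal Hf)=\mathcal H\big(f_t-\operatorname{Re}(z_tY\mathcal Hf)\big)+\partial_\alpha(z_tY\mathcal Hf). \tag{3.3}
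$$
Apply this to $f_0=\psi\circ X$, for which $\mathcal Hf_0=z_\alpha R$. With (1.1) we get
$$
z_\alpha R_t=H+z_tR_\alpha,\qquad H=\mathcal Hf_1,\qquad f_1=-\operatorname{Im}z-\tfrac12|R|^2 . \tag{3.4}
$$
Put $e_0=\partial_\alpha\bar PR$ and $e_1=\bar PH$. Both vanish in infinite depth.

**Lemma 3.2.** *For every $k$, the functions $\bar PR$, $e_1$, $\partial_t\bar PR$ and $\partial_te_1$ have $H^k$ norms $\lesssim1$.*

*Proof.* Let $\mathcal K=\mathcal G-|D|$, so that $\mathcal Hf=2Pf_\alpha-i\mathcal Kf$. A strip of width $\gtrsim1$ below the real axis is mapped into the fluid. The function $\mathcal Hf$ extends holomorphically to this strip, with $L^2$ norm $\lesssim\|f\|_{H^{1/2}}$. Its positive frequencies therefore decay exponentially.

Since $\bar P\mathcal Hf=-i\bar P\mathcal Kf$ and $\mathcal Kf$ is real, $\mathcal K$ maps $H^{1/2}$ to every $H^k$. It is symmetric, so by duality and interpolation it maps $L^2$ to every $H^k$.

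If $v$ is holomorphic, then $\bar P(vf)=\bar P(v\bar Pf)$, and Young's convolution inequality gives
$$\|\bar P(vf)\|_{H^k}\le C\|v\|_{L^2}\|\bar Pf\|_{H^{k+1}}.$$
We use this with $v=Y-1$ and $v=z_tY$. It bounds $\bar PR=\bar P(Y\mathcal Hf_0)$. Next, $\|f_1\|_{H^1}\lesssim1$, which bounds $e_1$ and $\|H\|_{L^2}$. By (3.4),
$$\partial_t\bar PR=\bar P(Ye_1)+\bar P(z_tYe_0),\qquad\|R_t\|_{L^2}\lesssim1 .$$
Hence $f_2=\partial_tf_1-\operatorname{Re}(z_tYH)$ is bounded in $L^2$. Finally, (3.3) gives $\partial_te_1=-i\bar P\mathcal Kf_2+\partial_\alpha\bar P(z_tYe_1)$. ∎

### 3.3 The cubic identity

Define
$$
m=2\operatorname{Re}(R_\alpha\bar Y)-b_\alpha,\qquad\mathcal C=D_t\log A+m .
$$
Differentiating $D_tz=\bar R$ in $\alpha$, we find
$$
D_t\log Y=R_\alpha\bar Y-m,\qquad D_t\log|z_\alpha|^2=m-b_\alpha . \tag{3.5}
$$

**Proposition 3.3.** *There is a function $e_2$ with $\|e_2\|_{H^s}\lesssim1$ such that*
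$$m=2\operatorname{Im}Q(R,\bar Y)+2\operatorname{Re}(e_0\bar Y),\tag{3.6}$$
$$A=1+Q(R,\bar R)-2\operatorname{Im}(\bar Re_0+e_1),\tag{3.7}$$
$$A\,\mathcal C=2\operatorname{Im}\mathcal T(A,\bar R;Y)-2\operatorname{Re}\mathcal T(b,\bar R;R_\alpha)+e_2 .\tag{3.8}$$

*Proof.* The formula for $b$ gives $m=2\operatorname{Re}\big(\bar P(R_\alpha\bar Y)-P(R\bar Y_\alpha)\big)$. Split $R=PR+\bar PR$ and use (2.2) to get (3.6).

By (3.1) and (3.4), $A=z_\alpha+iH+i\bar RR_\alpha$. As $A$ is real, $A-1=2\operatorname{Re}\bar P(A-1)$. Using $\bar P=\frac12(1+\operatorname{sgn}D)$, one computes
$$2\operatorname{Re}\,i\bar P(\bar RR_\alpha)=\operatorname{Re}(\bar R|D|R)-\tfrac12|D||R|^2+2\operatorname{Re}(i\bar Re_0).$$
The first two terms add up to $Q(R,\bar R)$, which proves (3.7).

Now differentiate the integral defining $Q$, moving both points with the flow of $b$:
$$D_tQ(R,\bar R)=2\operatorname{Re}Q(D_tR,\bar R)+\mathcal T(R,\bar R;b_\alpha)-\frac1\pi\int\frac{|\delta_hR|^2\,\delta_hb}{h^3}\,dh .$$
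After an integration by parts in $h$, the last two terms add up to $-2\operatorname{Re}\mathcal T(b,\bar R;R_\alpha)$. By (3.1), (2.3) and (3.6), the first term equals
$$2\operatorname{Im}Q(AY,\bar R)=-Am+2A\operatorname{Re}(e_0\bar Y)+2\operatorname{Im}\mathcal T(A,\bar R;Y).$$
Since $D_t\bar R=iA\bar Y-i$, the derivative of the last term in (3.7) is $-2A\operatorname{Re}(e_0\bar Y)+e_2$, where
$$e_2=2\operatorname{Re}e_0-2\operatorname{Im}(\bar R\,D_te_0+D_te_1).$$
Adding these identities gives (3.8). The bound on $e_2$ follows from Lemma 3.2 and (3.2). ∎

**Corollary 3.4.** *We have*
$$
\begin{gathered}
\|A-1\|_{H^{s_1+\sigma}}+\|E+i\|_{H^{s_1}}\lesssim1,\qquad\|A-1\|_{H^{s_1+\vartheta}}+\|E\|_{C^\vartheta}\lesssim N,\\
\|A\|_{C^{2\vartheta}}+\|m\|_{C^\varepsilon}+\|m\|_{H^{s_1+\vartheta-1/2}}+\|\mathcal C\|_{H^{s_1}}\lesssim N^2 .
\end{gathered}
$$
*In particular $\|D_tA\|_{L^\infty}\lesssim N^2$.*

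*Proof.* Apply Lemma 2.1 to (3.7), with $\theta_j=\frac12+\sigma$ or $\theta_j=\frac12+\vartheta$. The bounds on $E=-iAY$ follow, since $A\in C^{2\sigma}\subset C^\vartheta$. For (3.6), take $(\theta_1,\theta_2)=(\frac12+\vartheta,\vartheta)$.

For (3.8), take $\mu=0$ in the first term and $\mu=\frac12-\vartheta$ in the second. This gives
$$\|A\,\mathcal C\|_{H^{s_1}}\lesssim N\|A-1\|_{H^{s_1+1/2-\vartheta}}+N^2\|(R,b)\|_{H^{s_1+1-2\vartheta}}+1\lesssim N^2,$$
because $\vartheta>\frac14$. ∎

## 4. Straightening the vector field

Introduce the admissible coordinate
$$q(t,\alpha)=\int_0^\alpha A|z_\alpha|^2\,d\alpha',\qquad\beta=D_tq .$$
By (3.5), $\partial_\alpha\beta=D_tq_\alpha+b_\alpha q_\alpha=q_\alpha\,\mathcal C$.

From now on all functions are regarded as functions of $(t,q)$, and $\partial=\partial_q$. The Fourier multipliers and the forms $Q,\mathcal T$ refer to $q$. The bounds (3.2) and those of Corollary 3.4 remain valid. By (3.1) and (3.5), the equations are
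$$
D_tR=E+i,\qquad D_tE=-iA^2\partial R+nE, \tag{4.1}
$$
where
$$
D_t=\partial_t+\beta\partial,\qquad\partial\beta=\mathcal C,\qquad n=\mathcal C-2m . \tag{4.2}
$$
Only $\partial\beta$ will enter the estimates, so it does not matter that $\beta$ may be unbounded.

The first lemma says that $R$ and $E$ are still almost holomorphic.

**Lemma 4.1.** *For $p\in\{2,\infty\}$ and $\lambda\ge1$,*
$$\lambda^{1/2}\|\bar\Pi_\lambda R\|_{L^p}+\|\bar\Pi_\lambda E\|_{L^p}\lesssim\lambda^{-2\sigma-1/p}.$$
*For $p=\infty$, the left side is also $\lesssim N^2\lambda^{-2\vartheta}$.*

*Proof.* Let $\varphi_\lambda$ be the kernel of $\bar\Pi_\lambda$, and let $f$ be holomorphic as a function of $\alpha$. In the variable $\alpha$,
$$\bar\Pi_\lambda f=-\int\Big[\varphi_\lambda(\delta_hq)\,q_\alpha(\cdot-h)-\varphi_\lambda(hq_\alpha)\,q_\alpha\Big]\,\delta_hf\,dh .$$
Indeed, both kernels have mean zero, and the second one annihilates $f$. The bracket is
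$$\lesssim\lambda\langle\lambda h\rangle^{-4}\Big(|\delta_hq_\alpha|+\int_0^1|\delta_{\tau h}q_\alpha|\,d\tau\Big).$$
We have $\|\delta_hq_\alpha\|_{L^p}\lesssim|h|^{\sigma+1/p}$ and $\|\delta_hq_\alpha\|_{L^\infty}\lesssim N|h|^\vartheta$. This proves the bounds for the part of $R$ which is holomorphic in $\alpha$. It also proves them for $Y$ in place of $E$.

The other part of $R$ is smooth in $\alpha$ by Lemma 3.2. It is thus bounded in $H^{1+s_1}$ in the variable $q$, which suffices.

Finally, in $E=-iAY$ split $A=S_{\lambda/16}A+(1-S_{\lambda/16})A$. The first piece sees only the functions $\bar\Pi_\kappa Y$ with $\kappa\sim\lambda$. The second is estimated by Corollary 3.4. ∎

The second lemma identifies the quadratic part of $n$.

**Lemma 4.2.** $\ \big\||E|^2n-4A^2\operatorname{Re}Q(R,\bar E)\big\|_{H^{s_1}}\lesssim N^2$.

*Proof.* Write $\simeq$ for equality modulo terms with $H^{s_1}$ norm $\lesssim N^2$. Let $Q^\alpha$ denote the form $Q$ in the variable $\alpha$. Put $j=\alpha_q=|Y|^2/A$ and $j_h=\int_0^1j(\cdot-\tau h)\,d\tau$. Then
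$$Q^\alpha(R,\bar Y)-\frac1jQ(R,\bar Y)=\frac1{2\pi}\int\delta_hR\;\delta_h\bar Y\;k_h\,\frac{dh}{h^2},\qquad k_h=\frac{j(\cdot-h)}{j_h^2}-\frac1j .$$
Let $\underline h=\min(1,|h|)$. The three factors have $H^{s_1}$ norms $\lesssim\underline h^{1/2}$, $1$, $1$. Their $L^\infty$ norms are $\lesssim N\underline h^{1/2+\vartheta}$, $N\underline h^\vartheta$, $N\underline h^\vartheta$.

By the tame product rule, their product has $H^{s_1}$ norm $\lesssim N^2\underline h^{1/2+2\vartheta}$. This is integrable against $dh/h^2$, so $Q^\alpha(R,\bar Y)\simeq j^{-1}Q(R,\bar Y)$.

Next, $\bar Y=-i\bar E/A$. By (2.3) and Lemma 2.1, $Q(R,\bar Y)\simeq-iA^{-1}Q(R,\bar E)$. Hence (3.6) gives $m\simeq-2|Y|^{-2}\operatorname{Re}Q(R,\bar E)$. It remains to use $n\simeq-2m$ and $|E|^2=A^2|Y|^2$. ∎

## 5. Frequency localization and symmetrization

We write $\mathcal R(\tau)$ for any family of functions, indexed by dyadic $\lambda$, whose $L^2$ norms are $\lesssim N^3c_\lambda\lambda^{-\tau}$ with $\sum c_\lambda^2\le1$ at each time. For $\tau>0$, this class is stable under summation over the indices $\nu\ge\lambda/4$.

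For $\varphi\in C_0^\infty$ and $0<\theta<1$, the kernel representation gives
$$
\|[\varphi(D/\lambda),F]\|_{L^p\to L^p}\lesssim\lambda^{-\theta}\|F\|_{C^\theta},\qquad\|[\varphi(D/\lambda),D_t]\|_{L^p\to L^p}\lesssim N^2 . \tag{5.1}
$$
Moreover, if the spectrum of $f$ lies in $|\xi|\le\lambda/8$, then
$$
\|[\Pi_\lambda,F]f\|_{L^2}\le C\|(1-S_{\lambda/8})F\|_{L^2}\|f\|_{L^\infty}. \tag{5.2}
$$

### 5.1 The localized equations

**Lemma 5.1.** *(a) We have*
$$D_tR_\nu=E_\nu+\mathcal R(s),\qquad D_tE_\nu=-iA^2\partial R_\nu+(nE)_\nu+\mathcal R(s_1).$$

*(b) We have*
$$\|D_tE^\nu+iA^2\partial R^\nu\|_{L^\infty}\lesssim N^2,\qquad\|D_t\partial R^\nu-\partial E^\nu\|_{L^\infty}\lesssim N^2\nu^{1/2}.$$

*(c) The functions $f=nE$ and $f=\operatorname{Re}Q(R,\bar E)$ satisfy $\|f\|_{L^\infty}+\|f\|_{H^{s_1+\vartheta-1/2}}\lesssim N^2$. For $F\in\{\bar E,A^2\}$, one has $[\Pi_\nu,F]f=\mathcal R(s_1)$.*

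*Proof.* In (a) and (c), split the argument of each commutator with $S_{\nu/16}$. Use (5.1) on the high frequencies and (5.2) on the low ones.

(a) We have $\|(1-S_{\nu/8})\beta\|_{L^2}\lesssim N^2c_\nu\nu^{-1-s_1}$, while $\|\partial R^\nu\|_{L^\infty}\lesssim\nu^{1/2}$ and $\|\partial E^\nu\|_{L^\infty}\lesssim\nu$. This handles the commutators with $D_t$. Also,
$$\|[\Pi_\nu,A^2]\partial R\|_{L^2}\lesssim N^2\nu^{-2\vartheta}\nu^{1-s}+N\nu^{-s_1-\vartheta}\cdot N\nu^{1/2-\vartheta},$$
which is acceptable since $2\vartheta>\frac12$.

(b) The first bound follows from (5.1), from $\|nE\|_{L^\infty}\lesssim N^2$, and from
$$\|[S_{2\nu},A^2]\partial R\|_{L^\infty}\lesssim N^2\nu^{-2\vartheta}\nu^{1/2}+\sum_{\kappa\ge\nu}N^2\kappa^{-2\vartheta}\kappa^{1/2}.$$
If $\varphi_\nu$ is the kernel of $S_{2\nu}$, the second quantity equals $\int\varphi_\nu'(h)\,\delta_h\beta\;\partial R(\cdot-h)\,dh$. Apply the Cauchy–Schwarz inequality.

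(c) The bounds on $f$ come from Corollary 3.4 and Lemma 2.1. The commutator has norm $\lesssim N^3\nu^{-s_1+1/2-2\vartheta}+N^2c_\nu\nu^{-s_1}$. ∎

### 5.2 The normal form

For $\lambda\ge16$, define
$$
U^{(\lambda)}=\sum_{\nu\ge\lambda/4}R_\nu\bar E^\nu,\qquad\Theta^{(\lambda)}=\sum_{\nu\ge\lambda/4}\big(E_\nu\bar E^\nu+iA^2R_\nu\,\partial\bar R^\nu\big),
$$
and set $U_\lambda=\Pi_\lambda U^{(\lambda)}$, $\Theta_\lambda=\Pi_\lambda\Theta^{(\lambda)}$. Note that $\lambda^{1/2}\|U^{(\lambda)}\|_{L^2}+\|\Theta^{(\lambda)}\|_{L^2}\lesssim c_\lambda\lambda^{-s_1}$.

**Proposition 5.2.** *We have*
$$
D_tU_\lambda=\Theta_\lambda+\mathcal R(s),\qquad D_t\Theta_\lambda=-iA^2\partial U_\lambda+\mathcal R(s_1). \tag{5.3}
$$
*Moreover, for $p\in\{2,\infty\}$,*
$$
\lambda^{1/2}\|U_\lambda-\bar ER_\lambda\|_{L^p}+\|\Theta_\lambda-\bar EE_\lambda\|_{L^p}\lesssim\lambda^{-2\sigma-1/p}, \tag{5.4}
$$
*and, pointwise,*
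$$
|\Delta_\lambda R|\lesssim|U_\lambda|+N^2\lambda^{-1}. \tag{5.5}
$$

*Proof.* By Lemma 5.1 (a), (b) and the bound on $D_tA$, we have $D_tU^{(\lambda)}=\Theta^{(\lambda)}+\mathcal R(s)$ and
$$
D_t\Theta^{(\lambda)}+iA^2\partial U^{(\lambda)}=\sum_{\nu\ge\lambda/4}(nE)_\nu\bar E^\nu+2iA^2\Sigma+\mathcal R(s_1), \tag{5.6}
$$
where
$$\Sigma=\sum_{\nu\ge\lambda/4}\big(E_\nu\,\partial\bar R^\nu+R_\nu\,\partial\bar E^\nu\big).$$
Apply $\Pi_\lambda$. Both $\Sigma$ and $\partial U^{(\lambda)}$ have $L^2$ norm $\lesssim\lambda^{1/2-s_1}$. So by (5.1), commuting $\Pi_\lambda$ with $A^2$ and with $D_t$ produces acceptable errors. It remains to see that the two main terms on the right of (5.6) cancel.

In the first of them, $\bar E^\nu$ may be replaced by $\bar E$, because $\|E-E^\nu\|_{L^\infty}\lesssim N\nu^{-\vartheta}$. Then (5.1), Lemma 5.1 (c) and Lemma 4.2 give, modulo $\mathcal R(s_1)$,
$$\Pi_\lambda\sum_\nu(nE)_\nu\bar E^\nu\equiv\bar E\,\Pi_\lambda(nE)\equiv\Pi_\lambda(|E|^2n)\equiv4A^2\,\Pi_\lambda\operatorname{Re}Q(R,\bar E).$$
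By (2.1) and (2.2), for any $f$ and $g$,
$$\Pi_\lambda Q(f,g)=-i\,\Pi_\lambda\sum_{\nu\ge\lambda/4}\big(f_\nu\,\partial\bar Pg^\nu+g_\nu\,\partial\bar Pf^\nu\big).$$
Use this for $2\operatorname{Re}Q(R,\bar E)=Q(R,\bar E)+Q(E,\bar R)$. By Lemma 4.1,
$$\|\partial\bar PR^\nu\|_{L^\infty}\lesssim N^2,\qquad\|\partial\bar PE^\nu\|_{L^\infty}\lesssim N^2\nu^{1/2}.$$
Hence the terms containing these two functions are $\mathcal R(s_1)$. By conjugation, $\bar P$ may also be dropped from $\partial\bar P\bar E^\nu$ and $\partial\bar P\bar R^\nu$. We obtain
$$2\Pi_\lambda\operatorname{Re}Q(R,\bar E)=-i\,\Pi_\lambda\Sigma+\mathcal R(s_1),$$
which is the required cancellation. This proves (5.3).

For (5.4), replace $\bar E^\nu$ by $\bar E$ and commute $\bar E$ with $\Pi_\lambda$. Each operation gains $\lambda^{-\sigma}$, since $\|E\|_{C^\sigma}\lesssim1$. The remaining term of $\Theta^{(\lambda)}$ is handled by $\|\partial R^\nu\|_{L^\infty}\lesssim\nu^{1/2-\sigma}$.

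With $\vartheta$ in place of $\sigma$, the same argument gives $\|U_\lambda-\bar ER_\lambda\|_{L^\infty}\lesssim N^2\lambda^{-1/2-2\vartheta}$. Together with Lemma 4.1, this proves (5.5). ∎

### 5.3 Symmetrization

Let $\omega_0\in C_0^\infty(\mathbf R)$ be real and equal to $|\xi|^{1/2}$ on $[-32,-\frac1{32}]$. Put $\omega_\lambda=\lambda^{1/2}\omega_0(D/\lambda)$. Let $\tilde\Pi_\lambda$ be a smooth cutoff to $[-4\lambda,-\lambda/4]$ with $\tilde\Pi_\lambda\Pi_\lambda=\Pi_\lambda$. Define
$$u_\lambda^\pm=\tilde\Pi_\lambda(\Theta_\lambda/A)\mp i\,\omega_\lambda U_\lambda .$$

**Corollary 5.3.** *We have $\|u^\pm_\lambda\|_{L^2}\lesssim c_\lambda\lambda^{-s_1}$ and*
$$
\big(\partial_t+\beta\partial\pm iA\,\omega_\lambda\big)u_\lambda^\pm=\mathcal R(s_1). \tag{5.7}
$$
*For $p\in\{2,\infty\}$,*
$$
\lambda^{1/2}\|\Delta_\lambda R\|_{L^p}+\|\Delta_\lambda E\|_{L^p}\lesssim\|u^+_\lambda\|_{L^p}+\|u^-_\lambda\|_{L^p}+\lambda^{-2\sigma-1/p}. \tag{5.8}
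$$

*Proof.* Let $v=\tilde\Pi_\lambda(\Theta_\lambda/A)$, and note that $i\partial U_\lambda=\omega_\lambda^2U_\lambda$. Use (5.3), the bound on $D_tA$, and (5.1) with $\theta=2\vartheta>\frac12$. This gives
$$D_tv=-A\,\omega_\lambda^2U_\lambda+\mathcal R(s_1),\qquad D_t\,\omega_\lambda U_\lambda=A\,\omega_\lambda v+\mathcal R(s_1),$$
and (5.7) follows.

By (5.1) with $\theta=\sigma$, we have $\|v-\Theta_\lambda/A\|_{L^p}\lesssim\lambda^{-2\sigma-1/p}$. So (5.8) follows from (5.4) and Lemma 4.1. ∎

## 6. Regularity of the coefficients along the rays

Fix a large dyadic $\lambda$ and a constant $C_1\lesssim1$, and put $\ell=\lambda^{-3/4}$. We call a $C^1$ curve $q(t)$ *slow* if
$$|\dot q(t)-\beta(t,q(t))|\le C_1\big(\lambda^{-1/2}+\ell N(t)^2\big).$$
With $J_\rho(q)=[q-\rho,q+\rho]$, define
$$L(t,q)=1+\sup_{\rho\ge\ell}\rho^{-1/3}[R(t)]_{1/2+\varepsilon,\,J_\rho(q)} .$$

**Proposition 6.1.** *If $\lambda\ge\mathcal F$, then $\int_IL(t,q(t))^2\,dt\le\mathcal F$ for every slow curve.*

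*Proof. Step 1: local smoothing.* Let $\kappa\ge16$ be dyadic and $\rho\ge\max(\ell,\kappa^{-1})$. Write $U=U_\kappa$ and $\Theta=\Theta_\kappa$, and set
$$\mathfrak e=\kappa A^{-2}\operatorname{Im}(\bar U\Theta)-\operatorname{Re}(\bar\Theta\,\partial U).$$
By (5.1) and (5.3), $D_t\partial U=\partial\Theta+\mathcal R(s-1)$. Therefore (5.3) gives
$$
D_t\mathfrak e+\tfrac12\partial\big(\kappa|U|^2+|\Theta|^2\big)=\mathfrak f,\qquad\|\mathfrak f\|_{L^1}\lesssim N^3\kappa^{-2s_1},\qquad\|\mathfrak e\|_{L^1}\lesssim\kappa^{-2s_1}.
$$
Let $\Phi=\arctan\big((q-q(t))/\rho\big)$ and $\Phi'=\partial\Phi$. Since $|\partial\beta|\lesssim N^2$ and $\rho\ge\ell$, we have $|D_t\Phi|\lesssim N^2+\lambda^{-1/2}\Phi'$. Multiply the identity by $\Phi$ and integrate over $I\times\mathbf R$:
$$
\mathcal J:=\iint\Phi'\big(\kappa|U|^2+|\Theta|^2\big)\lesssim\mathcal F\kappa^{-2s_1}+\lambda^{-1/2}\iint\Phi'|\mathfrak e| .
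$$
The weight $\Phi'$ varies at the scale $\rho\ge1/\kappa$, so Bernstein's inequalities hold with this weight. In particular $\iint\Phi'|\mathfrak e|\lesssim\kappa^{1/2}\mathcal J$. The last term can thus be absorbed if $\kappa\le\lambda/C_2$, for a suitable constant $1\le C_2\lesssim1$.

Put
$$R^*_{\kappa,\rho}(t)=\sup_q\Big\langle\frac{q-q(t)}\rho\Big\rangle^{-1}|\Delta_\kappa R(t,q)| .$$
By (5.5) and the weighted Bernstein inequality, $(R^*_{\kappa,\rho})^2\lesssim\kappa\rho\int\Phi'|U|^2dq+N^4\kappa^{-2}$. Since $s_1>\frac58+4\varepsilon$, we conclude that
$$
\|R^*_{\kappa,\rho}\|_{L^2(I)}\le\mathcal F\,(\kappa\rho)^{1/2}\kappa^{-7/8-4\varepsilon}\qquad\text{for }\kappa\le\lambda/C_2 . \tag{6.1}
$$
This is trivially true for $1\le\kappa<16$. For every $\kappa$, (3.2) gives
$$
\|R^*_{\kappa,\rho}\|_{L^2(I)}\le\mathcal F\,\kappa^{-3/4-4\varepsilon}. \tag{6.2}
$$

*Step 2: summation.* Let $\ell\le\rho\le1$. By Bernstein's inequality,
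$$
[R]_{1/2+\varepsilon,J_\rho(q(t))}\lesssim\rho^{1/2-\varepsilon}\Big(1+\sum_{1\le\kappa<1/\rho}\kappa R^*_{\kappa,1/\kappa}\Big)+\sum_{\kappa\ge1/\rho}\kappa^{1/2+\varepsilon}R^*_{\kappa,\rho}.
$$
By (6.1), the first part has $L^2(I)$ norm at most $\mathcal F\rho^{3/8}$.

In the last sum use (6.1) for $\kappa\le\kappa_0=\rho^{-4/3}/C_2$, and (6.2) for $\kappa>\kappa_0$. This is allowed because $\rho\ge\ell$ implies $\kappa_0\le\lambda/C_2$. We get
$$\mathcal F\big(\rho^{1/2}\kappa_0^{1/8-3\varepsilon}+\kappa_0^{-1/4-3\varepsilon}\big)\le\mathcal F\rho^{1/3+4\varepsilon}.$$
Divide by $\rho^{1/3}$ and sum over dyadic $\rho$. The radii $\rho\ge1$ contribute $\lesssim1$, since $R\in C^{1/2+\sigma}$. ∎

**Proposition 6.2.** *For all $(t,q)$ and all $\rho\ge\ell$,*
$$\operatorname*{osc}_{J_\rho(q)}A\lesssim(L^2+N^4)\rho^{2/3+\varepsilon},\qquad\operatorname*{osc}_{J_\rho(q)}\partial\beta\lesssim(L^2+N^4)\rho^{1/3+\varepsilon},$$
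*where $L=L(t,q)$.*

*Proof.* For $\rho\ge1$, use the $L^\infty$ bounds. Let $\rho\le1$. The hypotheses and the conclusion of Lemma 2.2 are invariant, up to constants, under bi-Lipschitz maps. We may therefore apply it in the variable $\alpha$ to (3.7) and (3.8).

For $R$ take $(\theta_j,\gamma_j)=(\frac12+\varepsilon,\frac13)$, with constant $L$. For $A$ take $(\frac12,0)$, with constant $N^2$. For $b$ take $(\frac34,0)$, with constant $N$. We obtain
$$\operatorname{osc}Q(R,\bar R)\lesssim L^2\rho^{2/3+2\varepsilon},$$
$$\operatorname{osc}\mathcal T(A,\bar R;Y)+\operatorname{osc}\mathcal T(b,\bar R;R_\alpha)\lesssim LN^2\rho^{1/3+\varepsilon}.$$
The last term of (3.7) has $C^{3/4}$ norm $\lesssim N$, and $e_2$ is bounded in $C^{1/2}$. Finally, dividing (3.8) by $A$ costs $\|A\,\mathcal C\|_{L^\infty}\operatorname{osc}(1/A)\lesssim N^4\rho^{1/2}$. ∎

## 7. The parametrix and the dispersion estimate

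This section is purely linear. It is written in units in which the wave packets have width one.

Let $|I|\le1$, $\Lambda\ge1$ and $\omega(\xi)=\pm\Lambda^2\omega_0(\xi/\Lambda)$. Let $A$ and $\beta$ be smooth real functions on $I\times\mathbf R$ with
$$C_0^{-1}\le A\le C_0,\qquad|\partial\beta(t,\cdot)|\le\mathsf n(t),\qquad\mathsf n\ge1 .$$
Define
$$
w(t,y)=\mathsf n(t)+\sup_q\frac{\Lambda^2|A(t,q)-A(t,y)|+\Lambda|\partial\beta(t,q)-\partial\beta(t,y)|}{\langle q-y\rangle}.
$$
In this section, implicit constants depend only on $C_0$. The triangle inequality gives
$$
w(t,y')\lesssim\langle y'-y\rangle\,w(t,y),\qquad w\lesssim\Lambda^2\mathsf n . \tag{7.1}
$$

**Theorem 7.1.** *There is $\delta_0=\delta_0(C_0)>0$ with the following property. Assume that $\int_Iw(t,y(t))\,dt\le\delta_0$ for every $C^1$ curve such that*
$$|\dot y-\beta(t,y)|\le C_0\|\omega_0'\|_{L^\infty}\Lambda+\mathsf n(t).$$
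*Let $u$ have spectrum in $[-4\Lambda,-\Lambda/4]$ and solve $(\partial_t+\beta\partial+iA\,\omega(D))u=f$. Then*
$$\|u\|_{L^4(I;L^\infty)}\lesssim\mathcal D:=\|u\|_{L^\infty(I;L^2)}+\|f\|_{L^1(I;L^2)}.$$

### 7.1 The bicharacteristics

Let $A_0,\beta_0$ be the convolutions of $A,\beta$ with an even, smooth probability density supported in $[-1,1]$. Set
$$p(t,y,\xi)=\beta_0(t,y)\,\xi+A_0(t,y)\,\omega(\xi).$$
For $k=1,2,3$, we have $|\partial^kA_0|\lesssim\Lambda^{-2}w$ and $|\partial^{k+1}\beta_0|\lesssim\Lambda^{-1}w$. For $|q-y|\le1$,
$$
\Lambda^2|A(q)-A_0(y)|+\Lambda\,|\beta(q)-\beta_0(y)-\partial\beta_0(y)(q-y)|\lesssim w(y). \tag{7.2}
$$

Since $|\beta-\beta_0|\le\mathsf n$, the hypothesis of the theorem applies to every solution of $\dot y=p_\xi$, $\dot\xi=-p_y$.

Let $\chi(\xi)$ be the indicator function of $[-8\Lambda,-\Lambda/8]$. As $|\dot\xi|\le\mathsf n|\xi|+Cw$, a trajectory which meets $\{\chi=1\}$ stays in $-16\Lambda\le\xi\le-\Lambda/16$, provided $\delta_0$ is small. In that region $p_{\xi\xi}$ has constant sign, and
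$$
\begin{gathered}
|p_{\xi\xi}|\sim1,\qquad|p_{\xi\xi\xi}|\lesssim1,\qquad|p_{y\xi\xi}|\lesssim\Lambda^{-2}w,\\
|p_{yy}|+|p_{y\xi}|+|p_{yyy}|+|p_{yy\xi}|\lesssim w .
\end{gathered}
$$

Let $(y^t,\xi^t)$ be such a trajectory, equal to $(y,\xi)$ at time $t'$, and let $\tau=|t-t'|$. Write $(y_k,\xi_k)=\partial_\xi^k(y^t,\xi^t)$. The first variation solves
$$\dot y_1=p_{y\xi}y_1+p_{\xi\xi}\xi_1,\qquad\dot\xi_1=-p_{yy}y_1-p_{y\xi}\xi_1 .$$
By Gronwall's lemma,
$$
\xi_1=1+O(\delta_0),\qquad|y_1|\sim\tau . \tag{7.3}
$$
Differentiating once more, we have between $t'$ and $t$
$$|\dot y_2|\lesssim w|y_2|+|\xi_2|+w\tau+1,\qquad|\dot\xi_2|\lesssim w\big(|y_2|+|\xi_2|+\tau+\Lambda^{-2}\big).$$
Hence
$$
|\xi_2|\lesssim\delta_0\tau\qquad\text{if }\tau\ge\Lambda^{-2}. \tag{7.4}
$$

### 7.2 The dispersion estimate

Fix a real function $\phi\in C_0^\infty(-1,1)$ with $\|\phi\|_{L^2}=1$. Set
$$\varphi_{y,\xi}(q)=e^{i\xi(q-y)}\phi(q-y),\qquad Wu(y,\xi)=(2\pi)^{-1/2}\langle u,\varphi_{y,\xi}\rangle .$$
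The map $W$ is an isometry from $L^2(\mathbf R)$ to $L^2(\mathbf R^2)$.

Label the trajectories by their position at the initial time of $I$. Along each of them, let $\varpi^t$ be the primitive of $\xi p_\xi-p$ vanishing at that time. Let $\mathcal U(t)$ be the unitary operator on $L^2(\mathbf R^2)$ which multiplies by $e^{i\varpi^t}$ and then transports along the flow. Our parametrix is
$$\mathcal S(t)=W^*\chi\,\mathcal U(t).$$

**Lemma 7.2.** *We have $\|\mathcal S(t)\mathcal S(t')^*\|_{L^1\to L^\infty}\lesssim|t-t'|^{-1/2}$. Consequently, $\|\mathcal S(t)c\|_{L^4(I;L^\infty)}\lesssim\|c\|_{L^2}$.*

*Proof.* Parametrize the trajectories by their position $(y,\xi)$ at time $t'$. The kernel is
$$\frac1{2\pi}\iint e^{i\Psi}\chi(\xi)\chi(\xi^t)\,\phi(q-y^t)\,\phi(q'-y)\,d\xi\,dy,$$
where
$$\Psi=\varpi^t-\varpi^{t'}+\xi^t(q-y^t)-\xi(q'-y).$$
It is $O(\Lambda)$, which suffices when $\tau\le\Lambda^{-2}$.

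Let $\tau\ge\Lambda^{-2}$ and fix $y$. Hamilton's equations give $\partial_\xi(\varpi^t-\varpi^{t'})=\xi^ty_1$. Hence
$$\partial_\xi^2\Psi=\xi_2\,(q-y^t)-\xi_1y_1 .$$
On the support of the amplitude $|q-y^t|\le1$, so $|\partial_\xi^2\Psi|\gtrsim\tau$ by (7.3) and (7.4).

By (7.3), $y^t$ and $\xi^t$ are monotone in $\xi$. The integration in $\xi$ thus reduces to an interval on which this lower bound holds and the amplitude has total variation $O(1)$. Van der Corput's lemma bounds the $\xi$ integral by $C\tau^{-1/2}$, and $y$ ranges over an interval of length $2$.

The second assertion follows by the $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality. ∎

### 7.3 Proof of Theorem 7.1

Let $c(t)$ be $\mathcal U(t)^{-1}Wu(t)$, restricted to the trajectories which meet $\{\chi=1\}$. Then $\mathcal S(t)c(t)=W^*\chi Wu(t)$.

The operator $W^*\chi W$ is a Fourier multiplier, equal to $1+O(\Lambda^{-k})$ on the spectrum of $u$ for every $k$. Hence
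$$
\|u-\mathcal S(t)c\|_{L^\infty}\lesssim\|u\|_{L^2},\qquad\|(1-\chi)Wu\|_{L^2}\lesssim\Lambda^{-1}\|u\|_{L^2}. \tag{7.5}
$$

*Step 1: the equation for $c$.* Along a trajectory, with $\varphi=\varphi_{y,\xi}$ and $\zeta=q-y$,
$$\partial_t(e^{i\varpi}\varphi)=-i\big(p+p_y\zeta+p_\xi(D-\xi)\big)e^{i\varpi}\varphi .$$
Therefore $\sqrt{2\pi}\,|\partial_tc|$ is at most $|\langle f,\varphi\rangle|$ plus the moduli of the five terms
$$
\begin{gathered}
\xi\,\big\langle u,(\beta-\beta_0-\zeta\,\partial\beta_0)\varphi\big\rangle,\qquad\big\langle u,e^{i\xi\zeta}D\big((\beta-\beta_0)\phi(\zeta)\big)\big\rangle,\\
\big\langle\omega(D)u,(A-A_0)\varphi\big\rangle,\qquad\omega(\xi)\,\partial A_0\,\langle u,\zeta\varphi\rangle,\\
A_0\,\big\langle\big(\omega(D)-\omega(\xi)-\omega'(\xi)(D-\xi)\big)u,\varphi\big\rangle .
\end{gathered}
$$
Here $A,\beta$ are evaluated at $q$, while $A_0,\beta_0$ and their derivatives are evaluated at $y$.

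Since $|\omega''|\lesssim1$, Plancherel's theorem in $y$ shows that the last term has $L^2(\mathbf R^2)$ norm $\lesssim\|u\|_{L^2}$.

Let $\tilde u=\Lambda^{-2}\omega(D)u$, and recall that $|\xi|\lesssim\Lambda$. Up to a bounded factor, each of the first four terms is the Fourier transform at $\xi$ of $u$ or $\tilde u$ times a window. The window is independent of $\xi$, supported in $|\zeta|\le1$, and bounded by $Cw(t,y)$, by (7.2).

Using Plancherel's theorem in $\xi$, we obtain $|\partial_tc|\le F+wG$ along the flow, where
$$
\|F\|_{L^1(I;L^2)}\lesssim\mathcal D,\qquad\int G(t,y,\xi)^2\,d\xi\lesssim\int_{|q-y|\le1}\big(|u|^2+|\tilde u|^2\big)\,dq .
$$

*Step 2: the weighted estimate.* Set
$$\mathcal X=\big\|\sup_t|c(t)|\big\|_{L^2},\qquad\mathcal Y^2=\iiint wG^2\,dy\,d\xi\,dt .$$
The quantity $\mathcal Y$ is finite by (7.1). The flow preserves $dy\,d\xi$, so the Cauchy–Schwarz inequality along each trajectory gives
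$$\mathcal X\lesssim\mathcal D+\delta_0^{1/2}\mathcal Y .$$
On the other hand, by (7.1), at each time
$$\iint wG^2\lesssim\int w\,(|u|^2+|\tilde u|^2)\lesssim\int w|u|^2\lesssim\iint w\,|Wu|^2 .$$
Integrate in time. The region $\chi=1$ contributes at most $\delta_0\mathcal X^2$. By (7.1) and (7.5), the rest contributes $\lesssim\mathcal D^2$. Thus $\mathcal Y^2\lesssim\delta_0\mathcal X^2+\mathcal D^2$, and for small $\delta_0$ we get $\mathcal Y\lesssim\mathcal D$.

*Step 3: conclusion.* We can now write $\partial_tc=F'+w^{1/2}G'$, where $w$ is evaluated along the flow and
$$\|F'\|_{L^1(I;L^2)}+\|G'\|_{L^2(I;L^2)}\lesssim\mathcal D .$$
The contributions of the initial value and of $F'$ to $\mathcal S(t)c(t)$ are bounded by Lemma 7.2 and Minkowski's inequality.

By the same lemma and the Cauchy–Schwarz inequality, the map
$$G'\longmapsto\mathcal S(t)\int_Iw^{1/2}G'\,dt'$$
is bounded from $L^2(I;L^2)$ to $L^4(I;L^\infty)$. Since $2<4$, the Christ–Kiselev lemma [8] shows that it remains bounded when the integral is restricted to $t'<t$. In view of (7.5), the theorem is proved. ∎

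## 8. The Strichartz estimates

*Proof of Theorem 1.4.* In (5.7), replace $q$ by $\ell q$, where $\ell=\lambda^{-3/4}$. We obtain the equation of Theorem 7.1 with
$$\Lambda=\lambda^{1/4},\qquad C_0\lesssim1,\qquad\mathsf n=CN^2,\quad C\lesssim1 .$$
The curves appearing in that theorem are slow in the sense of Section 6, for a suitable $C_1\lesssim1$. Since $\Lambda^2=\ell^{-2/3}$ and $\Lambda=\ell^{-1/3}$, Proposition 6.2 gives
$$w\lesssim N^2+\ell^\varepsilon(L^2+N^4).$$

Divide $I$ into at most $\mathcal F$ intervals, independent of $\lambda$, on each of which $\int N^2dt$ is small enough. By Proposition 6.1, the hypothesis of Theorem 7.1 holds on each of them as soon as $\lambda\ge\mathcal F$. Scaling back and summing over the intervals, we get
$$\|u_\lambda^\pm\|_{L^4(I;L^\infty)}\le\mathcal F\,\ell^{-1/2}\lambda^{-s_1}=\mathcal F\lambda^{-\sigma-1/8}.$$
For $\lambda\le\mathcal F$, this follows from Bernstein's inequality. As $2\sigma>\sigma+\frac18$, (5.8) now yields
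$$\lambda^{1/2}\|\Delta_\lambda R\|_{L^4(I;L^\infty)}+\|\Delta_\lambda E\|_{L^4(I;L^\infty)}\le\mathcal F\lambda^{-\sigma-1/8}.$$
Since $r'<\sigma+\frac58$, we deduce that
$$\|R\|_{L^4(I;C^{r'})}+\|E\|_{L^4(I;C^{r'-1/2})}\le\mathcal F .$$
The change of variable $q\mapsto x$ is admissible. By (3.1),
$$
V-iB=R,\qquad\eta_x=\frac{\operatorname{Re}E}{\operatorname{Im}E},\qquad\operatorname{Im}E\le-a_0 . \tag{8.1}
$$
The theorem follows. ∎

## 9. A priori estimates

**Proposition 9.1.** *There is $\delta>0$ such that, for all $T\le T_0$,*
$$M_s(T)\le\mathcal F\Big(M_{s,0}+T^\delta\mathcal F\big(M_s(T)+Z_r(T)\big)\Big).$$

*Proof.* Let
$$\mathcal E(t)=\sum_{\pm}\sum_{\lambda\ge16}\lambda^{2s_1}\|u_\lambda^\pm(t)\|_{L^2}^2 .$$
Both $\|\partial\beta\|_{L^\infty}$ and $\|[A,\omega_\lambda]\|_{L^2\to L^2}$ are $\lesssim N^2$. So (5.7) gives $|\dot{\mathcal E}|\lesssim N^3$, and by Hölder's inequality
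$$
\sup_I\mathcal E\le\mathcal F(M_{s,0})+T^{1/4}\mathcal F . \tag{9.1}
$$

Choose $s'\in(\frac98,s)$ with $2(s'-1)>s-1$. By (1.1), (1.2) and Corollary 3.4, the time derivatives of $\psi,\eta,B,V$ have $L^2$ norms $\lesssim1$. Interpolation then gives, for some $\delta'>0$,
$$
M_{s'}(T)\le CM_{s,0}+T^{\delta'}\mathcal F . \tag{9.2}
$$

The functions $u_\lambda^\pm$ do not depend on $s$. We may thus use (5.8) with $s'$ in place of $s$. The constant then depends only on $M_{s'}(T)$. For $p=2$ the remainder is $\lambda^{-2(s'-1)-1/2}$, which is square summable after multiplication by $\lambda^{s_1}$. Hence
$$\|R\|_{H^s}+\|E+i\|_{H^{s_1}}\le\mathcal F(M_{s'}(T))\,(1+\mathcal E)^{1/2}.$$

The change of variable $q\mapsto x$ is admissible at the level $s'$, and $s<\frac32<s'+\frac12$. It therefore preserves these two spaces, with constants $\mathcal F(M_{s'}(T))$. Using (8.1) and $\psi_x=V+B\eta_x$, we obtain
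$$M_s(T)\le\mathcal F(M_{s'}(T))\,\big(1+\sup_I\mathcal E\big).$$
Combining this with (9.1) and (9.2) proves the proposition. ∎

*Proof of Theorem 1.2.* Let $\mathcal M(T)=M_s(T)+Z_r(T)$. Fix $r'$ as in Theorem 1.4. Interpolate the Hölder norms in $Z_r$ between those in $Z_{r'}$ and $L^\infty$, and use Hölder's inequality in time. By Theorem 1.4, this gives $Z_r(T)\le T^\delta\mathcal F(\mathcal M(T))$, after decreasing $\delta$ if necessary.

With Proposition 9.1, we find a non-decreasing function $\mathcal F$, independent of the solution, such that
$$\mathcal M(T)\le\mathcal F\big(K_0+T^\delta\mathcal F(\mathcal M(T))\big).$$
Take $K_1>\max(K_0,\mathcal F(K_0+1))$, and then $T_1\le T_0$ with $T_1^\delta\mathcal F(K_1)\le1$. The inequality shows that $\mathcal M$ cannot take the value $K_1$ on $[0,T_1]$. Since $\mathcal M$ is continuous and $\mathcal M(0)\le K_0$, we conclude that $\mathcal M(T_1)<K_1$. ∎
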